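\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Euclidean Scaling Limits of Unimodular Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A criterion is given for the existence of the scaling limit of a unimodular random graph, which involves neither an ambient space nor a group action. Assume that an ergodic unimodular graph with bounded degrees has expected volume growth $O(r^k)$ along some sequence of radii and carries $k$ independent harmonic functions of linear growth. It is proved that the graph, its counting measure and its random walk converge jointly to a $k$-dimensional normed space with the Lebesgue measure and a non-degenerate Brownian motion. The convergence is in a Gromov-Hausdorff-type topology, after a vanishing proportion of the vertices is removed. This is a counterpart of the rigidity theorem of Cheeger, Colding and Minicozzi, with unimodularity in place of curvature. No doubling property, Poincar\'e inequality or heat kernel estimate is assumed. Examples show that both the growth rate and the number of harmonic functions are sharp.
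\\
\textbf{Keywords.} Gromov-Hausdorff-Prokhorov convergence, unimodular graph, harmonic function, shape theorem, invariance principle.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Scaling Limits of Random Graphs}

Which random graphs look like a Euclidean space from far away? The question concerns three objects at once: the graph distance, the counting measure and the random walk. The framework of Khezeli~\cite{Kh} provides a metrizable topology on boundedly-compact pointed metric spaces equipped with such structures. A sequence converges when its terms and its limit can be embedded isometrically in one boundedly-compact space so that the roots converge, the spaces converge as closed subsets, the measures converge vaguely and the laws of the processes converge weakly (Subsections~3.6 and~4.9 of~\cite{Kh}). The framework does not tell which graphs converge. This is usually settled one model at a time, and the goal here is a general criterion.

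The natural class for such a criterion is that of unimodular graphs~\cite{AL}. It contains Cayley graphs, invariant percolation clusters and local limits of finite graphs; see~\cite{Kh2} for the corresponding class of limit spaces. Throughout, $(G,o)$ is an infinite connected ergodic unimodular random graph with degrees at most $D$. It has vertex set $V$, graph distance $d$ and closed balls $B_r(x)$. The random walk $(X_n)$ starts at $o$, moves to each neighbor with probability $1/(2D)$ and stays put otherwise. It differs from the simple random walk by an asymptotically linear time change.

\begin{definition}
\label{def:limit}
$G$ has a \textbf{$k$-dimensional Euclidean scaling limit} if there exist a deterministic norm $N$ on $\R^k$, a constant $0<\lambda<\infty$ and sets $V_r\subseteq V$ containing $o$ such that the following hold as $r\to\infty$.
\begin{enumerate}[label=(\alph*)]
\item For every $R$, one has $r^{-k}|B_{Rr}(o)\setminus V_r|\to0$ a.s., and the probability that the walk leaves $V_r$ in its first $Rr^2$ steps tends to zero.
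\item Almost surely, $(V_r,d/r,o)$, equipped with $r^{-k}$ times the counting measure, converges to $(\R^k,N,0)$ equipped with $\lambda$ times the Lebesgue measure.
\item The convergence holds in probability jointly with the conditional law of $t\mapsto X_{\lfloor r^2t\rfloor}$ (stopped just before leaving $V_r$), whose limit is the law of the standard Brownian motion.
\end{enumerate}
\end{definition}

The sets $V_r$ discard thin parts of the graph, such as long dangling paths. They cannot be avoided in general (Example~\ref{ex:hair}).

\subsection{Results in the Literature}

Most known Euclidean limits come from a group action. Transitive graphs of polynomial growth converge to nilpotent Lie groups by the theorems of Gromov, Trofimov and Pansu~\cite{Gr,Tr,Pa}. For stationary random graphs in $\R^k$, the metric is treated by shape theorems~\cite{Bo,GM,CT} and the random walk by invariance principles~\cite{KV,BB,MP}. In these works, the coordinates are a part of the model, and the shape theorems also need independence or estimates on the distances. Without a group action, Benjamini and Hutchcroft~\cite{BH} obtained the limit $\R$ from graphs whose diameter is proportional to their volume. They considered it unlikely that polynomial growth alone has comparable consequences in the absence of transitivity.

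Riemannian geometry suggests what should be added to the growth assumption. On a complete manifold with nonnegative Ricci curvature and volume growth $O(r^k)$, the harmonic functions of linear growth form a space of dimension at most $k$ modulo constants (Li and Tam~\cite{LT}). Cheeger, Colding and Minicozzi~\cite{CCM} proved that each independent function of this kind splits off a line from every tangent cone at infinity.

Harmonic functions on random graphs of polynomial growth were studied by Benjamini, Duminil-Copin, Kozma and Yadin~\cite{BDKY} and by Ganguly, Lee and Peres~\cite{GLP}, who showed that those of sublinear growth are constant. Recently, Eberhard and Manners~\cite{EM} proved the bound of Li and Tam for Lipschitz harmonic functions on transitive graphs. These results go from the geometry of the graph to its harmonic functions. The present paper goes in the opposite direction.

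\subsection{An Intrinsic Criterion}

A function $h$ on $V$ has \textbf{linear growth} if $|h(x)|=O(1+d(o,x))$.

\begin{theorem}[Euclidean Scaling Limit]
\label{thm:main}
Let $k\ge1$ be an integer such that
\[
\liminf_{r\to\infty} r^{-k}\,\E|B_r(o)|<\infty .
\]
Assume that, with positive probability, $G$ has $k$ harmonic functions of linear growth that are linearly independent modulo constants. Then $G$ has a $k$-dimensional Euclidean scaling limit. If in addition $|B_\rho(x)|\geq c\rho^k$ for some $c>0$ and all $x$ and $\rho$, then one can let $V_r=V$.
\end{theorem}

The volume is bounded only from above and only along a sequence of radii, so not even tightness of the rescaled graphs is given. The conclusion holds along all scales. The proof also shows that $G$ is the Palm version of a stationary random graph in $\R^k$. So the group action, which is an assumption in the classical theorems, is a conclusion here.

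Theorem~\ref{thm:main} is deduced from a dichotomy that has no growth assumption (Theorem~\ref{thm:dichotomy}): a graph with $k$ equivariant harmonic coordinates either has a Euclidean scaling limit or satisfies $|B_r(o)|/r^k\to\infty$ a.s. The main analytic tool is a version of Allard's strong constancy lemma~\cite{All}. The way in which it combines positivity with a weak type estimate also appears in the work of De Philippis and Rindler~\cite{DR}. The passage from harmonic functions of linear growth to equivariant ones adapts the entropy arguments of~\cite{BDKY,GLP,EM}.

\subsection{The Structure of the Paper}

Section~\ref{sec:coordinates} states and proves the dichotomy. Section~\ref{sec:linear} constructs the harmonic coordinates and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:examples} shows that the assumptions are sharp and discusses percolation clusters.

\section{Graphs with Harmonic Coordinates}
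\label{sec:coordinates}

The results of this section are stated in Subsection~\ref{subsec:dichotomy} and are proved in Subsection~\ref{subsec:proofs}.

\subsection{Notation and Basic Definitions}

A random rooted graph, possibly with marks, is \textbf{unimodular} if it satisfies the \textbf{mass transport principle} $\E\sum_x g(o,x)=\E\sum_x g(x,o)$ for every measurable function $g\geq 0$ of the isomorphism class of the doubly-rooted marked graph. It is \textbf{ergodic} if every event that does not depend on the root has probability $0$ or $1$.

A \textbf{factor} is a function $F$ on $V$ such that $F(x)$ is a measurable function of the isomorphism class of the marked graph rooted at $x$. We write $\E F$ for $\E F(o)$. Factors on edges or paths, and factor subsets $Y\subseteq V$, are defined in the same way. The \textbf{density} of $Y$ is $\Prob[o\in Y]$.

Let $P$ be the transition matrix of the walk, which is symmetric. A function $h$ is \textbf{harmonic} if $Ph=h$. Let
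\[
\nabla_{xy}f:=f(y)-f(x),\qquad \Gamma(f,g)(x):=\sum_y P(x,y)\nabla_{xy}f\,\nabla_{xy}g,
\]
and $\Gamma(f):=\Gamma(f,f)$. The following facts are from Sections~2 and~4 of~\cite{AL}. A property that holds at the root a.s.\ holds at all vertices a.s. An ergodic unimodular marked graph, seen from the walk, is a stationary, reversible and ergodic Markov chain. In particular, $P$ is a self-adjoint Markov operator on factors and fixes only the constants.

The symbols $C$ and $c$ denote positive constants that may change from line to line. The Lebesgue measure is denoted by $\vol$.

\begin{definition}
\label{def:coordinates}
\textbf{Harmonic coordinates of rank $k$} are given by a random harmonic map $\Phi:V\to\R^k$ with $\Phi(o)=0$ such that
\begin{enumerate}[label=(\roman*)]
\item $(G,o)$ with the edge marks $z_{xy}:=\Phi(y)-\Phi(x)$ is unimodular,
\item the matrix factor $A(x):=\sum_yP(x,y)\,z_{xy}\otimes z_{xy}$ is integrable, and
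\item the components of $\Phi$ are a.s.\ linearly independent modulo constants.
\end{enumerate}
They are \textbf{normalized} if the marked graph is ergodic and $\E A=I$.
\end{definition}

The notation $z_{xy}$ is also used for non-adjacent vertices. Harmonic coordinates can always be normalized. Indeed, passing to an ergodic component does not change the law of $(G,o)$. After that, $\E A$ is invertible by~(iii) and one can apply a linear map.

\subsection{Motivation}

Draw $G$ in $\R^k$ by the map $\Phi$. The walk becomes a martingale, so it converges to a Brownian motion. But this says little about the graph, since the drawing might have infinitely many overlapping sheets or might cover a set of zero density. Also, vertices that are drawn at distance $\epsilon r$ might be at graph distance $r$. The last possibility is normally excluded by a Poincar\'e inequality, which is not available here.

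Instead, spread the matrix $z_{xy}\otimes z_{xy}$ uniformly on each drawn edge. Harmonicity means that the resulting matrix field has no divergence, and by ergodicity, its local averages are close to scalar matrices. So multiplying it by a slowly varying function $f$ on $V$ gives an approximate equation for the \emph{Euclidean} gradient of the push-forward of $f$. The error is small only in $L^1$, but this is enough when $f\ge0$. The resulting inequality (Lemma~\ref{lem:smoothing}) excludes all three possibilities.

\subsection{The Dichotomy}
\label{subsec:dichotomy}

\begin{theorem}[Dichotomy]
\label{thm:dichotomy}
Let $\Phi$ be normalized harmonic coordinates of rank $k$. Then either $|B_r(o)|/r^k\to\infty$ a.s., or there exist a norm $N$ on $\R^k$, a constant $0<\lambda<\infty$ and a factor $b:V\to[0,\infty)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \label{d:metric} For every $\epsilon>0$, there exists $C_\epsilon$ such that a.s., for all $x,y\in V$,
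\[
|d(x,y)-N(z_{xy})|\le \epsilon\, d(x,y)+C_\epsilon+b(x)+b(y).
\]
\item \label{d:measure} The drawing of $G$ by $\Phi$ is the Palm version of a stationary ergodic random graph in $\R^k$ whose vertices, counted with multiplicity, have intensity $\lambda$. Also, $|B_r(o)|/r^k\to\lambda\,\vol\{N\le1\}$ a.s.
\item \label{d:walk} For almost every $(G,o,\Phi)$, the process $\Phi(X_{\lfloor r^2t\rfloor})/r$ converges weakly to the standard Brownian motion. Also, $n^{-1/2}\max_{j\le n}b(X_j)\to0$ in probability.
\end{enumerate}
\end{theorem}

The norm is given by the variational formula~\eqref{eq:norm} below.

\begin{corollary}[Convergence]
\label{cor:convergence}
In the second case of Theorem~\ref{thm:dichotomy}, $G$ has a $k$-dimensional Euclidean scaling limit. If $|B_\rho(x)|\ge c\rho^k$ for all $x$ and $\rho$, then one can let $V_r=V$.
\end{corollary}

\subsection{Proofs and Auxiliary Lemmas}
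\label{subsec:proofs}

\subsubsection{A Smoothing Inequality}

Fix a smooth radial probability density $\eta$ on $\R^k$ that is positive exactly on the open unit ball, and let $\eta_s(a):=s^{-k}\eta(a/s)$. Until the end of the proof of Proposition~\ref{prop:process}, the constants $C$ and $c$ depend only on $k$. The first lemma is a quantitative form of Allard's lemma.

\begin{lemma}
\label{lem:allard}
Let $u\ge0$, $\mathsf E$ and $\mathsf m$ be smooth compactly-supported scalar, matrix and vector fields on $\R^k$ such that $\nabla u=\dive\mathsf E+\mathsf m$. Then, for all $s>0$,
\[
\|u-u*\eta_s\|_1\le C\sqrt{\|u\|_1\|\mathsf E\|_1}+Cs\|\mathsf m\|_1 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the fundamental solution of the Laplacian and $K_s:=\mathcal N-\mathcal N*\eta_s$. By the mean value property, $K_s$ vanishes outside the ball of radius $s$. By scaling, $\|\nabla K_s\|_1=Cs$. One has $w:=u-u*\eta_s=K_s*\Delta u=w_1+w_2$, where
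\[
w_1:=\sum_{i,j}\partial_i\partial_jK_s*\mathsf E_{ij},\qquad w_2:=\sum_i\partial_iK_s*\mathsf m_i .
\]
Clearly, $\|w_2\|_1\le Cs\|\mathsf m\|_1$. Since $\int w=0$, one has $\|w\|_1=2\int w^-$. Since $u\ge0$, one has $w^-\le \min(|w_1|,u*\eta_s)+|w_2|$.

Partition $\R^k$ into cubes $Q$ of side $s$. On $Q$, the function $u*\eta_s$ is at most $t_Q:=Cs^{-k}\|u\|_{L^1(5Q)}$, and $w_1$ depends only on the restriction of $\mathsf E$ to $3Q$. Convolution with $\partial_i\partial_j\mathcal N$ is of weak type $(1,1)$ by the Calder\'on-Zygmund theorem (Chapter~II of~\cite{St}). So the same holds for $\partial_i\partial_jK_s$, uniformly in $s$. By cutting off $\mathsf E$, one gets $\vol(Q\cap\{|w_1|>t\})\le C\|\mathsf E\|_{L^1(5Q)}/t$. This volume is also at most $s^k$. The geometric mean of the two bounds gives
\[
\int_Q\min(|w_1|,t_Q)\le C\int_0^{t_Q}\sqrt{s^k\|\mathsf E\|_{L^1(5Q)}/t}\;dt\le C\sqrt{\|u\|_{L^1(5Q)}\|\mathsf E\|_{L^1(5Q)}} .
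\]
The claim follows by summing over $Q$ and the Cauchy-Schwarz inequality.
\end{proof}

For a finitely-supported function $f\ge0$ on $V$, define
\[
U_\ell f(a):=\sum_xf(x)\eta_\ell(a-\Phi(x)),\qquad
\mathcal V(f):=\sum_{x,y}P(x,y)(1+|z_{xy}|)|\nabla_{xy}f| .
\]
Note that $\|U_\ell f\|_1=\|f\|_1$. Also, since $\Phi$ is harmonic and $P$ is symmetric,
\begin{equation}
\label{eq:parts}
\sum_{x,y}P(x,y)\,z_{xy}\nabla_{xy}F=0\quad\text{for every finitely-supported }F .
\end{equation}

\begin{lemma}
\label{lem:smoothing}
For every $\epsilon>0$, there exist constants $\ell_0,C_\epsilon$ and a factor $e\ge0$ with $\E e\le\epsilon$ such that the following holds. For all $\ell\ge\ell_0$, $s>0$ and finitely-supported $f\ge0$, the function $u:=U_\ell f$ satisfies
\[
\|u-u*\eta_s\|_1\le C\sqrt{\|f\|_1\big(\|ef\|_1+C_\epsilon\mathcal V(f)\big)}+Cs\,\mathcal V(f).
\]
\end{lemma}

\begin{proof}
Let $F_a(x):=f(x)\eta_\ell(a-\Phi(x))$. One has
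\begin{equation}
\label{eq:leibniz}
\nabla_{xy}F_a=f(x)\big(\eta_\ell(a-\Phi(y))-\eta_\ell(a-\Phi(x))\big)+\eta_\ell(a-\Phi(y))\nabla_{xy}f .
\end{equation}
So \eqref{eq:parts} for $F_a$ is the equation $\dive\mathsf T=\mathsf m$, where
\begin{align*}
\mathsf T(a)&:=\sum_{x,y}P(x,y)f(x)\,z_{xy}\otimes z_{xy}\int_0^1\eta_\ell(a-\Phi(x)-tz_{xy})\,dt,\\
\mathsf m(a)&:=\sum_{x,y}P(x,y)\,z_{xy}\,\eta_\ell(a-\Phi(y))\nabla_{xy}f .
\end{align*}
Hence, $\nabla u=\dive(uI-\mathsf T)+\mathsf m$ and $\|\mathsf m\|_1\le\mathcal V(f)$. By Lemma~\ref{lem:allard}, it remains to bound $\|\mathsf T-uI\|_1$.

Since $P$ fixes only the constants, the images of bounded factors under $1-P$ are dense among the mean-zero factors in $L^1$. So one can write $A-I=\Lambda-P\Lambda+e_0$, where $\Lambda$ is a bounded matrix factor and $\E|e_0|\le\epsilon/2$. Translating $\eta_\ell$ by a vector of length at most $|z|$ changes it by at most $\omega(z):=C\min(1,|z|/\ell_0)$ in $L^1$. Therefore, $\mathsf T$ differs from $a\mapsto\sum_xF_a(x)A(x)$ by at most $\sum_{x,y}P(x,y)f(x)|z_{xy}|^2\omega(z_{xy})$ in $L^1$. Also, by the symmetry of $P$,
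\[
\sum_xF_a(x)A(x)-u(a)I=\sum_xF_a(x)e_0(x)-\sum_{x,y}P(x,y)\Lambda(x)\nabla_{xy}F_a ,
\]
and \eqref{eq:leibniz} gives $\int|\nabla_{xy}F_a|\,da\le f(x)\omega(z_{xy})+|\nabla_{xy}f|$. It follows that $\|\mathsf T-uI\|_1\le\|ef\|_1+\|\Lambda\|_\infty\mathcal V(f)$, where
\[
e(x):=|e_0(x)|+\sum_yP(x,y)\big(|z_{xy}|^2+\|\Lambda\|_\infty\big)\omega(z_{xy}).
\]
By dominated convergence, $\E e\le\epsilon$ if $\ell_0$ is large enough.
\end{proof}

\subsubsection{The Point Process}

The quantity $\liminf_r|B_r(o)|/r^k$ does not depend on the root, so it is a.s.\ constant. \emph{In the rest of this section, it is assumed to be finite.}

\begin{lemma}
\label{lem:balls}
There exists $M<\infty$ such that for every $0<\beta<1$, there exists $\ell_0$ with the following property. Let $\ell\ge\ell_0$, let $\rho_0<\infty$ and let $Y$ be a factor subset of density at most $\beta$. Then, with positive probability, there are $x\in V$ and $\rho\ge\rho_0$ such that
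\begin{gather*}
n\le\|f\|_1\le Cn,\qquad n\le M\rho^k,\\
|Y\cap B_{2\rho}(x)|\le C\beta n,\qquad \|u-u*\eta_{\beta\rho}\|_1\le C\beta n,
\end{gather*}
where $n:=|B_\rho(x)|$, $f:=\min\big(1,(2-d(x,\cdot)/\rho)^+\big)$ and $u:=U_\ell f$.
\end{lemma}

\begin{proof}
Take $\ell_0,C_\epsilon,e$ from Lemma~\ref{lem:smoothing} for $\epsilon:=\beta^2$. One may assume $\rho_0\ge 1+C_\epsilon/\beta^2$. Call an integer $\rho\ge\rho_0$ \emph{regular} for $x$ if
\[
|B_{9\rho}(x)|\le M\rho^k\quad\text{and}\quad |B_{9\rho}(x)|\le 9^{k+1}|B_\rho(x)| .
\]
We first show that every vertex has a regular radius. There is a constant $M_0$ such that $q_i:=9^{-ik}|B_{9^i}(x)|\le M_0$ for infinitely many $i$. Start from a large such $i$ and decrease it as long as $q_{i-1}<q_i/9$. Since $q_i\geq 9^{-ik}$, the index $i$ at which this stops tends to infinity with the starting index. Then, $9^{i-1}$ is regular for $M:=9^kM_0$.

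Let $\rho(x)$ be the least regular radius of $x$ and choose $R$ such that $\Prob[\rho(o)\le R]\ge1/2$. Go through the radii $R,R-1,\ldots$ and at each radius, select a maximal family of vertices $x$ with this value of $\rho(x)$ subject to all selected balls $B_{3\rho(x)}(x)$ being disjoint. This can be done equivariantly by using i.i.d.\ labels. Let $\Sigma$ be the set of selected vertices. The balls $B_{6\rho(x)}(x)$, $x\in\Sigma$, cover $\{y:\rho(y)\le R\}$. So, for every factor $F\ge0$ with $\E F\le1$, the mass transport principle gives
\[
9^{k+1}\,\E\big[1_{\{o\in\Sigma\}}|B_{\rho(o)}(o)|\big]\ge\frac12,\qquad
\E\Big[1_{\{o\in\Sigma\}}\sum_{y\in B_{3\rho(o)}(o)}F(y)\Big]\le1 .
\]
Hence, with positive probability, there is a vertex $x$ with a regular radius $\rho$ such that $\sum_{B_{3\rho}(x)}F\le Cn$. Apply this to
\[
F(y):=\frac13\Big(\frac{\sum_wP(y,w)(1+|z_{yw}|)}{1+\sqrt k}+\frac{e(y)}{\beta^2}+\frac{1_Y(y)}{\beta}\Big).
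\]
One gets $\mathcal V(f)\le Cn/\rho$, $\|ef\|_1\le C\beta^2n$ and $|Y\cap B_{2\rho}(x)|\le C\beta n$. The claim now follows from regularity and Lemma~\ref{lem:smoothing}.
\end{proof}

Let $\nu_t(x):=|\{y:|z_{xy}|\le t\}|$. We use Wiener's ergodic theorem in the following form (Chapter~6 of~\cite{Kre}). Let $\R^k$ act ergodically on a $\sigma$-finite measure space $(\Omega,\mathbb Q)$, preserving $\mathbb Q$, and let $H\in L^1(\mathbb Q)$. If $Q$ is a box with a corner at the origin, then the average of $H$ over the translations in $rQ$ converges a.e.\ to $\int H\,d\mathbb Q/\mathbb Q(\Omega)$. The limit is zero if $\mathbb Q(\Omega)=\infty$.

\begin{proposition}
\label{prop:process}
The drawing of $G$ by $\Phi$ is locally finite and is the Palm version of a stationary ergodic random graph with intensity $0<\lambda<\infty$. For every integrable factor $F$, almost surely,
\begin{equation}
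\label{eq:ergodic}
r^{-k}\sum_xF(x)\,\delta_{\Phi(x)/r}\longrightarrow\lambda\,\E F\cdot\vol\quad\text{vaguely.}
\end{equation}
\end{proposition}

\begin{proof}
Fix a small $\beta$, depending only on $k$, and take $\ell_0$ from Lemma~\ref{lem:balls}.

\emph{Local finiteness.} If it fails with positive probability, then it fails a.s. So $\nu_{\ell/4}(o)=\infty$ with probability at least $1-\beta/2$ for some $\ell\ge\ell_0$. Let $K$ be large. Let $Y$ be the set of $y$ for which fewer than $K$ vertices $w\in B_R(y)$ satisfy $|z_{yw}|\le\ell/4$. If $R=R(K)$ is large enough, $Y$ has density at most $\beta$. Apply Lemma~\ref{lem:balls} with $\rho_0:=2R$, and let $W$ be the union of the Euclidean balls of radius $\ell/4$ centered at $\Phi(y)$, $y\in B_\rho(x)\setminus Y$.

For such $y$, one has $f\ge1/2$ on $B_R(y)$. So $u\ge cK\ell^{-k}$ on $W$. On the other hand, $u*\eta_{\beta\rho}\le C\|f\|_1(\beta\rho)^{-k}\le CM\beta^{-k}$. So, if $K$ is large enough, then $u*\eta_{\beta\rho}\le u/2$ on $W$. Hence,
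\[
C\beta n\ge\frac12\int_Wu\ge c\,|B_\rho(x)\setminus Y|\ge c(1-C\beta)n ,
\]
which is a contradiction for small $\beta$.

\emph{The stationary version.} This step is the usual Palm inversion~\cite{Me}. Let $\mathrm{Vor}(x)$ be the Voronoi cell of $\Phi(x)$ in $\Phi(V)$. Define a measure $\mathbb Q$ on unrooted graphs with a locally finite map to $\R^k$ by
\[
\int H\,d\mathbb Q:=\E\Big[\frac1{\nu_0(o)}\int_{\mathrm{Vor}(o)}H(G,\Phi-a)\,da\Big].
\]
Write $[G,x]$ for the marked graph rooted at $x$. For measurable $H\ge0$, the mass transport principle gives
\begin{align*}
\int\sum_xH(\Phi(x),[G,x])\,d\mathbb Q&=\E\sum_x\frac1{\nu_0(x)}\int_{\mathrm{Vor}(x)}H(\Phi(o)-a,[G,o])\,da\\
&=\int_{\R^k}\E H(a,[G,o])\,da .
\end{align*}
This formula determines $\mathbb Q$ and shows that it is $\sigma$-finite and translation-invariant. It is ergodic since the marked graph is ergodic. Let $\lambda\in[0,\infty)$ be the inverse of its total mass. For an integrable factor $F\ge0$, apply Wiener's theorem to $\sum_xF(x)1_{[0,1]^k}(\Phi(x))$, whose integral is $\E F$. By inclusion-exclusion, one gets convergence of the averages over all rational boxes, and hence \eqref{eq:ergodic} holds $\mathbb Q$-a.e. Since \eqref{eq:ergodic} is not affected by translating $\Phi$, it also holds $\Prob$-a.s.

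\emph{Positivity of $\lambda$.} If $\lambda=0$, then $\nu_t(o)/t^k\to0$ a.s. Let $\ell:=\ell_0$ and let $Y$ be the set of $y$ such that $\ell^k\nu_{3s}(y)>\beta s^k$ for some $s\ge s_0$. For large $s_0\ge\ell$, it has density at most $\beta$. Apply Lemma~\ref{lem:balls} with $\rho_0:=s_0/\beta$, and let $s:=\beta\rho$ and $W:=\{u>0\}$. The set $W$ lies in the $\ell$-neighborhood of $\Phi(V)$. So
\[
\int_W(\eta_\ell*\eta_s)(a-\Phi(y))\,da\le\min\big(1,\,C\ell^k\nu_{3s}(y)s^{-k}\big).
\]
Multiplying by $f(y)$ and summing gives $\int_Wu*\eta_s\le C\beta n$. But $\int_Wu\ge n$, which contradicts $\|u-u*\eta_s\|_1\le C\beta n$ for small $\beta$. So $\lambda>0$, and $\lambda\mathbb Q$ is the desired stationary law.
\end{proof}

\subsubsection{The Shape Theorem}

The arguments below use \eqref{eq:ergodic} for countably many factors, which do not depend on the Lipschitz functions under study. Fix a realization for which all of these instances hold. By applying \eqref{eq:ergodic} to $|F|1_{\{|F|>K\}}$ for $K\in\mathbb N$, one obtains the following for each integrable factor $F$.
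\begin{equation}
\label{eq:ui}
\begin{minipage}{.82\textwidth}
\emph{The sum of $|F|$ over any $o(r^k)$ vertices $x$ with $|\Phi(x)|=O(r)$ is $o(r^k)$.}
\end{minipage}
\end{equation}

Functions $g_r:V\to\R$ \textbf{converge in density} to a measurable function $f:\R^k\to[-\infty,\infty]$ if $r^{-k}\sum_x\delta_{(\Phi(x)/r,\,g_r(x))}$ converges vaguely on $\R^k\times[-\infty,\infty]$ to $\lambda\,da\,\delta_{f(a)}$. For finite and continuous $f$, this means that for all $R$ and $\epsilon$, only $o(r^k)$ vertices satisfy both $|\Phi(x)|\le Rr$ and $|g_r(x)-f(\Phi(x)/r)|>\epsilon$.

\begin{lemma}[Compactness]
\label{lem:compact}
If $g_r$ is $(1/r)$-Lipschitz on $(V,d)$ and $r\to\infty$ along a sequence, then a subsequence converges in density.
\end{lemma}

\begin{proof}
By \eqref{eq:ergodic}, the above measures converge along a subsequence to $\lambda\,da\,\pi_a$, where each $\pi_a$ is a probability measure on $[-\infty,\infty]$. We should prove that $\pi_a$ is a Dirac measure for a.e.\ $a$. Let $t<t'$ be rational. Choose Lipschitz functions $h_1,h_2$ with values in $[0,1]$ that are equal to $1$ on $[-\infty,t]$ and $[t',\infty]$ respectively and whose supports are at a distance $\beta>0$. Let $\phi_i(a):=\int h_i\,d\pi_a$. It is enough to show that $\min(\phi_1,\phi_2)=0$ a.e.

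Let $0\le\chi\le1$ be smooth and supported in $\{|a|\le R\}$, and let $f_i:=h_i(g_r)\chi(\Phi/r)$. On an edge, $|\nabla_{xy}f_i|$ is at most $C(1+|z_{xy}|)/r$, and it vanishes unless $|\Phi|\le Rr$ at one of the endpoints. So \eqref{eq:ergodic} gives $\|f_i\|_1\le Cr^k$ and $\mathcal V(f_i)\le Cr^{k-1}$ for large $r$. Fix rational $\epsilon,\delta>0$, take $\ell:=\ell_0$ and $e$ from Lemma~\ref{lem:smoothing} and let $u_i:=U_\ell f_i$. Since $\|ef_i\|_1\le C\epsilon r^k$ for large $r$, one obtains
\[
\limsup_r r^{-k}\|u_i-u_i*\eta_{\delta r}\|_1\le C(\sqrt\epsilon+\delta),
\]
where $C$ does not depend on $\epsilon$ and $\delta$.

The factor $R_\ell(x):=\max\{d(x,y):|z_{xy}|\le2\ell\}$ is finite because $G$ is connected and its drawing is locally finite. The supports of $f_1$ and $f_2$ are at graph distance at least $\beta r$. Therefore, by \eqref{eq:ergodic},
\[
\int\min(u_1,u_2)\le\int_{\{u_2>0\}}u_1\le\big|\{x:|\Phi(x)|\le Rr,\ R_\ell(x)\ge\beta r\}\big|=o(r^k).
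\]
Finally, $(u_i*\eta_{\delta r})(ra)\to\lambda\,((\chi\phi_i)*\eta_\delta)(a)$ for every $a$. So Fatou's lemma gives
\[
\lambda\int\min\big((\chi\phi_1)*\eta_\delta,(\chi\phi_2)*\eta_\delta\big)\le C(\sqrt\epsilon+\delta).
\]
Letting $\epsilon,\delta\to0$ proves the claim.
\end{proof}

We now define $N$. Consider the $L^1$ space of antisymmetric factors $\theta$ on oriented edges, with the norm $\|\theta\|:=\E\sum_yP(o,y)|\theta_{oy}|$. Its dual is the space of bounded antisymmetric factors $\alpha$, under the pairing $\langle\alpha,\theta\rangle:=\E\sum_yP(o,y)\alpha_{oy}\theta_{oy}$. For a closed path $\gamma=(x_0,\ldots,x_n=x_0)$, let $c^\gamma_{xy}$ be the number of its steps from $x$ to $y$ minus the number of its steps from $y$ to $x$. Let $\mathcal Z$ be the linear span of the factors $\sum_\gamma w(\gamma)c^\gamma$, where $w$ is a bounded factor on the closed paths of some fixed length. Define the seminorm
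\begin{equation}
\label{eq:norm}
N(v):=\inf_{c\in\mathcal Z}\|v\cdot z+c\|,\qquad v\in\R^k .
\end{equation}
This is a version of the stable norm on homology. Its dual form resembles the variational formula of Krishnan~\cite{Kri} for first-passage percolation on $\Z^k$.

\begin{lemma}
\label{lem:gradient}
Assume $g_r$ is $(1/r)$-Lipschitz and converges in density to $f$ along a sequence.
\begin{enumerate}[label=(\roman*)]
\item \label{g:1} If $\varphi\in C_c^\infty(\R^k)$ and $h:\R\to\R$ is smooth and $1$-Lipschitz with $h'$ compactly supported, then
\[
r^{1-k}\sum_x\varphi(\Phi(x)/r)\,\Gamma(h(g_r),\Phi)(x)\longrightarrow-\lambda\int h(f)\nabla\varphi .
\]
\item \label{g:2} After a change on a null set, either $f\equiv\infty$, or $f\equiv-\infty$, or $f$ is finite and $|f(a)-f(a')|\le N(a-a')$ for all $a,a'$.
\item \label{g:3} If $g_r=g/r$ for a fixed function $g$, then $f$ is finite and $f(0)=0$.
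\end{enumerate}
\end{lemma}

\begin{proof}
\ref{g:1}. Let $f_r:=h(g_r)$ and $\varphi_r:=\varphi(\Phi/r)$. By \eqref{eq:parts} for $f_r\varphi_r$, the sum is equal to $-\sum_xf_r(x)\Gamma(\varphi_r,\Phi)(x)$. One has
\[
|r\nabla_{xy}\varphi_r-z_{xy}\cdot\nabla\varphi(\Phi(x)/r)|\le C|z_{xy}|\min(1,|z_{xy}|/r),
\]
and the left side vanishes unless $\Phi(x)/r$ or $\Phi(y)/r$ is in $\supp\varphi$. Apply \eqref{eq:ergodic} to the factors $\sum_yP(x,y)|z_{xy}|^2\min(1,|z_{xy}|/K)$, whose means tend to zero as $K\to\infty$. It follows that the expression in the claim is
\[
-r^{-k}\sum_xf_r(x)A(x)\nabla\varphi(\Phi(x)/r)+o(1).
\]
If $f_r$ is replaced here by $\psi(\Phi/r)$, where $\psi$ is continuous and $|\psi|\le\sup|h|$, then the limit is $-\lambda\int\psi\nabla\varphi$ by \eqref{eq:ergodic}. By convergence in density, the error of this replacement is asymptotically at most $CK\int_{\supp\varphi}|h(f)-\psi|+C\,\E[|A|1_{\{|A|>K\}}]$ for every $K$. This can be made arbitrarily small.

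\ref{g:2}. Let $c=\sum_\gamma w(\gamma)c^\gamma$ be a generator of $\mathcal Z$. By antisymmetry,
\[
\sum_{x,y}P(x,y)\varphi_r(x)c_{xy}\nabla_{xy}f_r=\frac1{2D}\sum_\gamma w(\gamma)\sum_i\big(\varphi_r(x_i)+\varphi_r(x_{i+1})\big)\nabla_{x_ix_{i+1}}f_r .
\]
Since $\gamma$ is closed, one may subtract a constant from $\varphi_r$ in the inner sum. So the inner sum has absolute value at most $Cr^{-2}\sum_i|z_{x_ix_{i+1}}|$, and it vanishes unless $\gamma$ meets the support of $\varphi_r$. By \eqref{eq:ergodic}, the total is $O(r^{k-2})$. Hence, after taking the inner product of~\ref{g:1} with $v$, one may replace $v\cdot z$ by $v\cdot z+c$ for any given $c\in\mathcal Z$. Since $|\nabla_{xy}f_r|\le1/r$, \eqref{eq:ergodic} gives
\[
\Big|\int h(f)\,\partial_v\varphi\Big|\le\|v\cdot z+c\|\int|\varphi| .
\]
Use this for rational $v$ and a minimizing sequence in \eqref{eq:norm}. It follows that $h(f)$ has a version which is $1$-Lipschitz with respect to $N$. The claim is obtained by letting $h$ run through nondecreasing functions that are the identity on larger and larger intervals.

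\ref{g:3}. Let $\mu(t)$ be a median of $g$ on $\{x:|\Phi(x)|\le t\}$ and let $L:=\max_{|v|=1}N(v)$. We claim that $|\mu(t)-\mu(t/2)|\le(2L+1)t$ for all large $t$. Otherwise, by Lemma~\ref{lem:compact}, there is a sequence of exceptions along which $(g-\mu(t))/t$ converges in density. By~\ref{g:2} and the choice of $\mu(t)$, the limit is finite and vanishes somewhere in the closed unit ball. So it is bounded by $2L$ on this ball, which is a contradiction. Summing over dyadic scales gives $|\mu(t)|\le(4L+2)t+O(1)$. By using this for $t=\delta r$, one sees that $f$ is finite and $\min_{|a|\le\delta}|f(a)|\le(4L+2)\delta$ for all $\delta>0$. So $f(0)=0$.
\end{proof}

\begin{proposition}[Shape Theorem]
\label{prop:shape}
Almost surely, $d(o,\cdot)/r$ converges in density to $N$. In addition, $N$ is a norm.
\end{proposition}

\begin{proof}
Let $f$ be a subsequential limit of $d(o,\cdot)/r$. Lemma~\ref{lem:gradient} gives $f\le N$. For the reverse inequality, let $v$ be rational. By the Hahn-Banach theorem, there is an antisymmetric factor $\alpha$ such that $|\alpha|\le1$, $\langle\alpha,v\cdot z\rangle=N(v)$ and $\alpha$ annihilates $\mathcal Z$. Let $\alpha(\gamma)$ be the sum of $\alpha$ along a closed path $\gamma$. For paths of a fixed length, the mass transport principle gives
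\[
0=\Big\langle\alpha,\sum_\gamma\alpha(\gamma)c^\gamma\Big\rangle=\frac1D\,\E\sum_{\gamma:\,x_0=o}\alpha(\gamma)^2 .
\]
Hence, $\alpha=\nabla g$ for a $1$-Lipschitz function $g$ with $g(o)=0$. Note that $\Gamma(g,\Phi)$ is an integrable factor and its mean $\xi$ satisfies $\xi\cdot v=N(v)$.

Along a further subsequence, $g/r$ converges in density to a Lipschitz function $\tilde f$ with $\tilde f(0)=0$. Apply Lemma~\ref{lem:gradient}\ref{g:1} with a function $h$ that is the identity on a neighborhood of $\tilde f(\supp\varphi)$. Then, $r\Gamma(h(g/r),\Phi)=\Gamma(g,\Phi)$ at all but $o(r^k)$ of the vertices in the sum, and both sides are bounded by $\sum_yP(x,y)|z_{xy}|$. So \eqref{eq:ui} and \eqref{eq:ergodic} give $\xi\int\varphi=-\int\tilde f\,\nabla\varphi$. Therefore, $\tilde f(a)=\xi\cdot a$. Since $d(o,\cdot)\ge g$, one obtains $f(v)\ge\xi\cdot v=N(v)$. So $f=N$, and the first claim follows from Lemma~\ref{lem:compact}.

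The first claim and \eqref{eq:ergodic} imply
\begin{equation}
\label{eq:lower}
\liminf_r r^{-k}|B_r(o)|\ge\lambda\,\vol\{N<1\}.
\end{equation}
The left side is finite by assumption. So $N$ is a norm.
\end{proof}

\subsubsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
\ref{d:metric}. By Propositions~\ref{prop:process} and~\ref{prop:shape}, $\nu_r(x)/r^k$ converges to a positive constant and
\[
\Theta_r(x):=r^{-k}\sum_{y:\,|z_{xy}|\le r}\min\Big(1,\frac{|d(x,y)-N(z_{xy})|}r\Big)\longrightarrow0
\]
for all $x$, almost surely. By Egorov's theorem, both convergences are uniform on a factor subset $S$ of positive density. By ergodicity, $S$ is a.s.\ nonempty.

Fix $0<\beta<1$, and let $x,y\in S$ and $r\ge|z_{xy}|$. If $r$ exceeds a constant depending on $\beta$, then at least $c(\beta r)^k$ vertices $w$ satisfy $|z_{yw}|\le\beta r$. Among them, at most $(\beta r)^k\Theta_{\beta r}(y)+2\beta^{-1}(2r)^k\Theta_{2r}(x)$ violate one of the inequalities
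\[
|d(y,w)-N(z_{yw})|\le\beta r,\qquad|d(x,w)-N(z_{xw})|\le\beta r .
\]
So, for $r\ge r_0(\beta)$, some $w$ satisfies both, and then $|d(x,y)-N(z_{xy})|\le C\beta r$. Take $r:=\max(|z_{xy}|,r_0(\beta))$. Since $N$ is a norm, it follows that $\Phi$ is $L$-Lipschitz on $S$ for some constant $L$ and that
\begin{equation}
\label{eq:onS}
|d(x,y)-N(z_{xy})|\le\epsilon\,d(x,y)+C_\epsilon\qquad(x,y\in S).
\end{equation}
Extend $\Phi|_S$ by $\Psi_i(x):=\inf_{s\in S}(\Phi_i(s)+L\,d(x,s))$. The map $\Psi$ is Lipschitz and $\Psi-\Phi$ is a factor. Let
\[
b:=C\big(d(\cdot,S)+|\Psi-\Phi|\big).
\]
If $s$ is a nearest point of $S$ to $x$, then $|z_{xs}|\le|\Psi(x)-\Phi(x)|+\sqrt kL\,d(x,S)$. So, if $C$ is large enough, \eqref{eq:onS} implies~\ref{d:metric}.

\ref{d:measure}. The first assertion is Proposition~\ref{prop:process}. Let every $x$ with $b(x)>K$ divide a unit mass equally among its nearest points in $S$. The received mass is a factor with mean $\Prob[b(o)>K]$. If $x\in B_r(o)$, then its nearest points $s$ satisfy $d(o,s)\le2r+d(o,S)$, and hence $|\Phi(s)|\le Cr$ for large $r$. So \eqref{eq:ergodic} gives
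\begin{equation}
\label{eq:far}
\limsup_r r^{-k}\big|\{x\in B_r(o):b(x)>K\}\big|\le C\,\Prob[b(o)>K].
\end{equation}
By~\ref{d:metric}, the other vertices of $B_r(o)$ satisfy $N(\Phi(x))\le(1+\epsilon)r+O(1)$. Together with \eqref{eq:ergodic} and \eqref{eq:lower}, this proves the second assertion.

\ref{d:walk}. The process $\Phi(X_n)$ is a martingale with stationary ergodic square-integrable increments. So the first assertion follows from the martingale invariance principle, whose conditions hold a.s.\ by Birkhoff's theorem and $\E A=I$.

For the second, we use the decomposition of Lyons and Zheng~\cite{LZ}. Let $F$ be a factor with $\E\Gamma(F)<\infty$, and let $\zeta:=PF-F$ and $\xi_j:=F(X_{j+1})-F(X_j)$. Then,
\[
2\big(F(X_n)-F(X_0)\big)=\sum_{j<n}\big(\xi_j-\zeta(X_j)\big)+\sum_{j<n}\big(\xi_j+\zeta(X_{j+1})\big)+\zeta(X_0)-\zeta(X_n).
\]
The terms of the first sum are martingale differences. By reversibility, so are those of the second sum in reversed time. Since $\zeta^2\le\Gamma(F)$, Doob's inequality gives
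\[
\E\max_{j\le n}|F(X_j)-F(X_0)|^2\le Cn\,\E\Gamma(F).
\]
Apply this to $F:=(b-K)^+$. Since $\E\Gamma(b)<\infty$, dominated convergence gives $\E\Gamma(F)\to0$ as $K\to\infty$. Now the claim follows from $b\le K+F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convergence}]
By~\ref{d:walk} and a diagonal argument, there are deterministic $t_r\to\infty$ such that $t_r/r\to0$ and $\Prob[\max_{j\le Rr^2}b(X_j)>t_r]\to0$ for all $R$. Let $V_r:=\{b\le t_r\}\cup\{o\}$. Then, condition~(a) of Definition~\ref{def:limit} holds by \eqref{eq:far}. By \eqref{eq:ergodic}, $r^{-k}\sum_{x\in V_r}\delta_{\Phi(x)/r}$ converges vaguely to $\lambda\,\vol$. In particular, $\Phi(V_r)/r$ becomes dense in every bounded set. Also, \ref{d:metric} gives
\begin{equation}
\label{eq:distortion}
|d(x,y)-N(z_{xy})|\le\epsilon\,d(x,y)+o(r),\quad\text{uniformly in }x,y\in V_r .
\end{equation}

Let $r_n\to\infty$. By \eqref{eq:distortion}, there are $R_n\to\infty$ and $\epsilon_n\downarrow0$ such that the map $\Phi/r_n$ changes the rescaled distances in $V_{r_n}\cap B_{R_nr_n}(o)$ by at most $2\epsilon_n$. Glue all of the spaces $(V_{r_n},d/r_n)$ to $(\R^k,N)$ by placing each $x$ in this set at distance $\epsilon_n$ from $\Phi(x)/r_n$. The resulting space is boundedly-compact and contains all of them isometrically. By \eqref{eq:distortion}, the remaining vertices of $V_{r_n}$ and their images under $\Phi/r_n$ both escape to infinity. So the roots, the sets and the measures converge, which proves~(b).

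Every sequence $(r_n)$ has a subsequence along which, a.s., the conditional probability of leaving $V_{r_n}$ before time $Rr_n^2$ tends to zero for all $R$. Along it, \ref{d:walk} shows that the laws of the stopped walks converge in the glued space. This proves~(c).

If $|B_\rho(x)|\ge c\rho^k$ for all $x$ and $\rho$, then~(a) implies that every vertex of $B_{Rr}(o)$ is within distance $o(r)$ of $V_r$. So one can glue all of $V$ along the same points.
\end{proof}

\section{Harmonic Functions of Linear Growth}
\label{sec:linear}

\subsection{Existence of Harmonic Coordinates}

The harmonic functions in Theorem~\ref{thm:main} are not assumed to be equivariant, and nothing is assumed about their gradients. The next result fills this gap.

\begin{theorem}[Harmonic Coordinates]
\label{thm:coordinates}
Assume $\liminf_r\E\log|B_r(o)|/\log r<\infty$. If, with positive probability, $G$ has $k$ harmonic functions of linear growth that are linearly independent modulo constants, then it has harmonic coordinates of rank $k$.
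\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Jensen's inequality, Theorem~\ref{thm:coordinates} applies. By Fatou's lemma, $\liminf_r|B_r(o)|/r^k<\infty$ a.s. So the second case of Theorem~\ref{thm:dichotomy} holds, and the claim is Corollary~\ref{cor:convergence}.
\end{proof}

\subsection{Proofs and Auxiliary Lemmas}

The growth condition of Theorem~\ref{thm:coordinates} is assumed in this subsection. Let $\mathcal H$ be the space of harmonic functions of linear growth modulo constants, and let
\[
\|h\|_*:=\limsup_{x\to\infty}|h(x)|/d(o,x).
\]
This seminorm does not depend on the root. Let $\mathbf E_x$ denote the expectation for the walk started at $x$, given the graph. Define
\begin{align*}
Q_n^x(h)&:=\frac1n\mathbf E_x\big(h(X_n)-h(x)\big)^2=\frac1n\sum_{j<n}P^j\Gamma(h)(x),\\
\sigma_n(x)&:=\frac1n\mathbf E_x\,d(x,X_n)^2,\\
\kappa_n(x)&:=n\sum_yP(x,y)\sum_w\frac{\big(P^{n-1}(y,w)-P^n(x,w)\big)^2}{P^n(x,w)} .
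\end{align*}
For harmonic $h$, one has $\nabla_{xy}h=\sum_w(P^{n-1}(y,w)-P^n(x,w))(h(w)-h(x))$. As in~\cite{BDKY}, the Cauchy-Schwarz inequality gives
\begin{equation}
\label{eq:bdky}
\Gamma(h)(x)\le\kappa_n(x)\,Q^x_n(h).
\end{equation}
The following lemma is a variant of the main estimate of~\cite{GLP}.

\begin{lemma}
\label{lem:times}
There is an infinite set $\mathcal T\subseteq\mathbb N$ such that $\sup_{n\in\mathcal T}\E[\kappa_n+\sigma_n]<\infty$.
\end{lemma}

\begin{proof}
Let $H_n$ be the expected entropy of $P^n(o,\cdot)$ and $\delta_n:=H_{n+1}-H_n$. Write $\mathrm{KL}$ for the relative entropy. By stationarity,
\[
\delta_{n-1}=\E\sum_yP(o,y)\,\mathrm{KL}\big(P^{n-1}(y,\cdot)\,\|\,P^n(o,\cdot)\big).
\]
The likelihood ratios here are at most $2D$, and $(t-1)^2\le C(t\log t-t+1)$ on $[0,2D]$. So $\E\kappa_n\le Cn\delta_{n-1}$.

To bound $\sigma_n$, condition on $(G,o)$ and let $P_j^*(x,y):=P^j(o,y)P(y,x)/P^{j+1}(o,x)$ be the law of $X_j$ given $X_{j+1}=x$. One has
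\[
\E\,\mathrm{KL}\big(P^*_j(X_{j+1},\cdot)\,\|\,P(X_{j+1},\cdot)\big)=\E\log\frac{P^j(o,X_j)}{P^{j+1}(o,X_{j+1})}=\delta_j .
\]
Let $f:=d(o,\cdot)$, $\xi_j:=f(X_{j+1})-f(X_j)$, $\zeta:=Pf-f$ and $\zeta_j:=P_j^*f-f$. Pinsker's inequality gives $\E(\zeta-\zeta_j)^2(X_{j+1})\le2\delta_j$. Also,
\begin{align*}
2f(X_n)={}&\sum_{j<n}\big(\xi_j-\zeta(X_j)\big)+\sum_{j<n}\big(\xi_j+\zeta_j(X_{j+1})\big)\\
&+\sum_{j<n}(\zeta-\zeta_j)(X_{j+1})+\zeta(X_0)-\zeta(X_n).
\end{align*}
The first two sums consist of forward and backward martingale differences respectively, with variances at most $1$. Hence,
\[
\sqrt{n\,\E\sigma_n}\le\sqrt n+1+\sum_{j<n}\sqrt{\delta_j}.
\]

Let $a_i:=H_{2^{i+1}}-H_{2^i}\geq 0$ and $\bar a_i:=\sum_{l\le i}2^{-(i-l)/2}a_l$. Since $H_n\le\E\log|B_n(o)|$, one has $\sum_{i<m}\bar a_i\le4H_{2^m}\le Cm$ for infinitely many $m$. So $\bar a_i$ is bounded along an infinite set of indices. For such an index $i$, choose $n$ such that $2^i\le n-1<2^{i+1}$ and $\delta_{n-1}\le2^{-i}a_i$. Then, $n\delta_{n-1}\le C$ and
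\[
\sum_{j<n}\sqrt{\delta_j}\le\sqrt{\delta_0}+\sum_{l\le i}\sqrt{2^la_l}\le\sqrt{\delta_0}+\sqrt{2^i\bar a_i}\sum_{l\le i}2^{-(i-l)/4}\le C\sqrt n .
\]
These values of $n$ form the desired set.
\end{proof}

\begin{lemma}
\label{lem:domination}
There is an integrable factor $K$ such that, almost surely, $\Gamma(h)\le K\|h\|_*^2$ for all $h\in\mathcal H$. In particular, $\|\cdot\|_*$ is a norm on $\mathcal H$.
\end{lemma}

\begin{proof}
Let $w_n:=1/(1+\sigma_n)$ and $K:=2\liminf_{n\in\mathcal T}\kappa_n/w_n$. Given $h$, $x$ and $\epsilon>0$, one has $|h(y)-h(x)|\le(\|h\|_*+\epsilon)d(x,y)+O(1)$ uniformly in $y$. So $Q_n^x(h)\le2(\|h\|_*+\epsilon)^2/w_n(x)$ for large $n$. By \eqref{eq:bdky}, it only remains to prove that $\E K<\infty$.

Since $d(X_1,X_{n+1})\le d(X_0,X_n)+2$, one has $\sqrt{P\sigma_n}\le\sqrt{\sigma_n}+2/\sqrt n$. So Jensen's inequality gives $Pw_n\ge 1/(1+P\sigma_n)\ge w_n-2/\sqrt n$. Let $w$ be a weak $L^2$ limit of $w_n$ along a subsequence of $\mathcal T$. Then $Pw\ge w$, and the two sides have the same mean. Hence, $w$ is constant. It is positive, since $\E w_n\ge1/(1+\E\sigma_n)$.

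Let $K_m:=\min\big(m,\inf\{\kappa_n/w_n:n\in\mathcal T,\ n\ge m\}\big)$. For large $n\in\mathcal T$, one has $\E[K_mw_n]\le\E\kappa_n\le C$. So $w\,\E K_m\le C$. The claim follows by monotone convergence.
\end{proof}

The next proof follows the argument of Eberhard and Manners~\cite{EM}, with Lemma~\ref{lem:domination} in place of the Lipschitz assumption.

\begin{lemma}
\label{lem:finite}
Almost surely, $\mathcal H$ is finite-dimensional.
\end{lemma}

\begin{proof}
By Koml\'os's theorem~\cite{Ko}, every bounded sequence in $L^1$ has a subsequence whose Ces\`aro means converge a.s.\ to an integrable limit. So there are $n_1<n_2<\cdots$ in $\mathcal T$ such that $\bar\kappa_i:=\frac1i\sum_{j\le i}\kappa_{n_j}$ converges a.s.\ to an integrable factor $\kappa$. Let $\bar Q_i^x:=\frac1i\sum_{j\le i}Q^x_{n_j}$. Averaging the square roots of \eqref{eq:bdky} gives $\Gamma(h)(x)\le\bar\kappa_i(x)\bar Q_i^x(h)$. By Hopf's ergodic theorem~\cite{Kre}, $\frac1n\sum_{j<n}P^jF\to\E F$ at all vertices a.s., for $F=K$ and for $F=\kappa$. Fix a realization with these properties and a finite-dimensional subspace $\mathcal W\subseteq\mathcal H$.

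Lemma~\ref{lem:domination} gives $\limsup_nQ_n^x(h)\le\|h\|_*^2\,\E K$. So, along a subsequence, $\bar Q_i^x$ converges on $\mathcal W$ to a quadratic form $Q^x$ for every $x$. The function $x\mapsto Q^x(h)$ is bounded. It is also harmonic, because applying $P-1$ to $x\mapsto Q_n^x(h)$ gives $(P^n\Gamma(h)-\Gamma(h))/n$, and $P^nK/n\to0$. So it is constant by Lemma~\ref{lem:domination}. Write $Q:=Q^x$.

Now, $\Gamma(h)\le\kappa\,Q(h)$, so $Q$ is positive definite on $\mathcal W$. Let $h_1,\ldots,h_m$ be an orthonormal basis. On every edge,
\[
\sum_l(\nabla_{xy}h_l)^2=\max_{Q(h)=1}(\nabla_{xy}h)^2\le2D\kappa(x).
\]
So $\sum_l\Gamma(h_l)\le2D\kappa$. Averaging along the walk gives $m=\sum_lQ(h_l)\le2D\,\E\kappa$. This bound does not depend on $\mathcal W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coordinates}]
By the last two lemmas, the unit ball of $(\mathcal H,\|\cdot\|_*)$ is a compact convex set of finite dimension. It depends measurably on the graph, being the section of a Borel set with compact sections (Theorem~28.8 of~\cite{Ke}). It does not depend on the root, so by ergodicity, its dimension is at least $k$ a.s. Given the graph, choose the $k$ components of $\Phi$ independently and uniformly in this ball. They are a.s.\ linearly independent. The marked graph is unimodular, since the conditional law of the marks is invariant under isomorphisms and does not depend on the root. Finally, $\operatorname{tr}A\le kK$ is integrable.
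\end{proof}

\section{Examples and Connections to Other Notions}
\label{sec:examples}

\subsection{Sharpness of the Assumptions}

The first example is a discrete version of Laakso's construction~\cite{La}.

\begin{example}[Laakso-Type Graphs]
Let $m\ge1$, $1\le n_1<n_2<\cdots$ and $r_j:=2^{n_j}$. Let $\xi$ be a vector of $m$ independent uniform $2$-adic integers. Let $L_j$ be the set of $a\in\Z^m$ such that all coordinates of $a+\xi$ have $2$-adic valuation $n_j-1$. These sets are disjoint, and $L_j$ is a coset of $r_j\Z^m$. On $\Z^m\times\bigoplus_j\Z/2\Z$, use the lattice edges in the first factor and add an edge that flips the $j$th bit at every point of $L_j$. The edge set is stationary and ergodic under this abelian group. So it defines an ergodic unimodular graph with degrees at most $2m+1$, on which the $m$ coordinates are harmonic and Lipschitz.

The first $j$ bits can be set arbitrarily in $O(r_j)$ steps. Also, a box of radius $r$ meets at most one set $L_j$ with $r_j>8r$. So $|B_r(x)|$ is comparable to $r^m2^{J(r)}$, uniformly in $x$, where $J(r):=|\{j:r_j\le r\}|$.

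The spaces $(V,d/r_j,o)$ do not converge to a normed space. Indeed, within distance $O(r_j)$ of the root, there is a cycle of length $2r_j+2$ that flips the $j$th bit once at each of two points $a,a'\in L_j$. Every cycle shorter than $r_j$ flips this bit at $a$ an even number of times. So the long cycle is not a sum modulo $2$ of such short cycles. If the limit were a normed space, a finely triangulated disc in the limit would provide such a sum for large $j$. Two cases are of interest.
\begin{enumerate}[label=(\roman*)]
\item For $k\geq 2$, let $m=k-1$ and $n_j=j$. Then the growth is of order $r^k$. So $k-1$ harmonic functions are not enough in Theorem~\ref{thm:main}.
\item Let $m=k$ and let $\omega(r)\to\infty$ arbitrarily slowly. If $(n_j)$ is sparse enough, then the growth is $O(r^k\omega(r))$. So this weaker growth condition is not enough, even for the convergence of the metric.
\end{enumerate}
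\end{example}

\begin{example}[Dangling Paths]
\label{ex:hair}
Let $k\ge2$. Attach to the vertices of $\Z^k$ paths with i.i.d.\ lengths whose tail is of order $t^{-3/2}$. The mean length is finite, so the graph becomes unimodular after the usual size-biased choice of the root. The coordinates, extended as constants along the paths, are harmonic, and Theorem~\ref{thm:main} applies. But $B_r(o)$ meets about $r^{k-3/2}$ paths longer than $r$. So the spaces $(V,d/r,o)$ are not even tight, and the sets $V_r$ are needed.
\end{example}

\begin{example}[Without Unimodularity]
Join the origins of two copies of $\Z^k$ by an edge. The coordinates are harmonic and the growth is of order $r^k$, but the scaling limit consists of two normed spaces glued at a point.
\end{example}

\subsection{Percolation Clusters}

Consider any translation-invariant bond percolation on $\Z^k$. The cluster of the origin, marked with the directions of its edges and conditioned to be infinite, is unimodular. Let $G$ be an ergodic component. Subtract from the gradient of the position map its orthogonal projection on the $L^2$ closure of the gradients of bounded factors. This is the usual corrector construction. It gives a harmonic map $\Phi$, and $\E A$ is the diffusion matrix of the walk~\cite{KV,BB}.

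Since $|B_r(o)|\le(2r+1)^k$, Corollary~\ref{cor:convergence} implies that \emph{if the diffusion matrix is invertible, then the cluster has a $k$-dimensional Euclidean scaling limit}. For supercritical Bernoulli percolation, the shape theorem and the invariance principle are known~\cite{GM,BB,MP}. In the statement above, the shape theorem is deduced from the non-degeneracy of the walk. It needs no mixing, no uniqueness of the infinite cluster and no estimate on the chemical distance.

\end{document}
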